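\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CL}{\mathcal L}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title{H\"older continuity of the topological entropy for smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the topological entropy of $C^\infty$ diffeomorphisms of a closed surface is locally H\"older continuous wherever it is positive, with no assumption of hyperbolicity. We bound the exponent in terms of the entropy and the largest Lyapunov exponent, and we apply the result to the H\'enon family.
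\end{abstract}

\section{Introduction and statement of results}

This paper is about the way in which the topological entropy of a smooth surface diffeomorphism responds to a perturbation. We show that, as long as it is positive, it is a H\"older continuous function of the map. The map may have any number of homoclinic tangencies, of any order.

For Axiom A diffeomorphisms without cycles there is nothing to prove, since the entropy is locally constant. For general $C^\infty$ surface diffeomorphisms, it is lower semi-continuous by Katok's horseshoe theorem \cite{Ka}, and upper semi-continuous by the work of Yomdin \cite{Y1} and Newhouse \cite{N2}. These results give no rate. The question of a modulus was taken up by Yomdin \cite{Y2}, who obtained one-sided bounds of logarithmic type for analytic maps; see also \cite{BLY}.

Much more is known in dimension one. Guckenheimer \cite{Gu} proved that the entropy of the quadratic family is H\"older continuous. Dobbs and Mihalache \cite{DM} identified the exponent, at typical non-regular parameters, as the ratio of the entropy to the Lyapunov exponent of the critical value. These arguments follow the critical orbit, and a surface diffeomorphism has no finite set of orbits that could play this role. As far as we know, the H\"older continuity of the entropy has remained open on surfaces, even for the H\'enon family.

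A related situation appears in the study, by Leplaideur and Rios \cite{LR}, of a horseshoe that contains one orbit of quadratic tangency. In their Proposition 6.1 an unstable curve is split into a part that has been expanded and a part that is still held near the fold. No hyperbolicity is asked of the second part. It is estimated directly, at the price of a square root. The tangency therefore costs only a H\"older exponent, and the horseshoe keeps a H\"older coding, which is all that the thermodynamic formalism requires.

Our proof involves a similar splitting, for an arbitrary surface diffeomorphism. There is now no finite coding and no normal form for the folds. The coding is replaced by a space of additive functions of curves, H\"older continuous for the uniform distance, and the normal form is replaced by a count. The pieces of a curve that are not expanded are very few. In $n$ iterates, each of them amplifies an error by at most about $e^{n\Lambda}$, where $\Lambda$ is the largest Lyapunov exponent. In an $s$-H\"older norm this costs $e^{ns\Lambda}$, which is negligible against the total growth $e^{nh}$ as soon as $s<h/\Lambda$. We deduce that $e^h$ is an isolated eigenvalue of an operator that acts on the same space for all nearby maps.

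Several ingredients have known sources. The subdivision of curves is Yomdin's method \cite{Y1}, in the form given by Burguet \cite{Bu}. That stretches without expansion carry no entropy is the principle behind the neutral blocks of Buzzi, Crovisier and Sarig \cite{BCS1}. It led them to a spectral gap in a countable Markov coding of a fixed map \cite{BCS2}, which we do not use. Eigenfunctionals on curves go back to Margulis \cite{Ma}. The comparison of nearby curves through matched and unmatched pieces is taken from Demers and Liverani \cite{DL}, and was used for the entropy of billiards in \cite{BD}. The perturbation theory is that of Keller and Liverani \cite{KL}.

\subsection{Statement of the results}

Let $M$ be a closed $C^\infty$ surface, embedded in a Euclidean space. Curves are compact, oriented and immersed, and $\ell$ denotes their length. For $f,g\in\Diff^\infty(M)$ we write $h(f)$ for the topological entropy, and
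$$d(f,g)=\max_{x\in M}|f(x)-g(x)|,\qquad \Lambda(f)=\lim_{n\to\infty}\frac1n\log\max_{x\in M}\|Df^n(x)\|.$$
Ruelle's inequality gives $h(f)\leq\Lambda(f)$. All neighborhoods are taken in $\Diff^\infty(M)$.

\medskip\noindent
{\bf Theorem A}
\textit{Let $f\in\Diff^\infty(M)$ satisfy $h(f)>0$. There exist $r\geq2$, $\alpha>0$ and $C>0$ such that
$$|h(g)-h(g')|\leq C\,d(g,g')^\alpha$$
for all $g,g'$ in some $C^r$-neighborhood of $f$.}

\medskip

The next result makes the exponent explicit at the point $f$. Its lower bound is a quantitative form of Katok's semi-continuity theorem.

\medskip\noindent
{\bf Theorem B}
\textit{Let $f$ be as in Theorem A. There is an integer $k\geq1$ such that $\ell(f^n\gamma)=O(n^{k-1}e^{nh(f)})$ for every $C^\infty$ curve $\gamma$. For any such $k$ and any $0<\alpha<h(f)/\Lambda(f)$, there exist $r$ and $C$ such that
$$-C\,d(f,g)^{\alpha}\leq h(g)-h(f)\leq C\,d(f,g)^{\alpha/k}$$
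for all $g$ in some $C^r$-neighborhood of $f$. Moreover, for a given $\alpha$, the exponent $\alpha/k$ can be replaced by $\alpha$ for all $f$ in an open and dense subset of $\{h>\alpha\Lambda\}$.}

\medskip

For $b\neq0$, let $h(a,b)$ be the entropy of the H\'enon map $(x,y)\mapsto(x^2-a-by,x)$ on its set of bounded orbits in $\R^2$.

\medskip\noindent
{\bf Corollary C}
\textit{The function $h(a,b)$ is locally H\"older continuous on the set where it is positive.}

\begin{remark}
Positivity cannot be dropped from Theorem A. The time-one map of a Hamiltonian flow with a homoclinic loop has zero entropy. It is classical that a transverse splitting of size $t$ creates a horseshoe for an iterate of order $\log(1/t)$, and hence entropy at least $c/\log(1/t)$. The ratio $h/\Lambda$ in Theorem B is the analogue of the exponent found in \cite{DM}, but we do not prove that it is optimal.
\end{remark}

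\subsection{Structure of the paper}

In section \ref{sec-arcs} we cut the iterates of a curve into almost straight arcs and count them. In section \ref{sec-normal} we show that, on average over these arcs, the normal direction is contracted. This gives a Lasota--Yorke inequality for H\"older functions of arcs (section \ref{sec-space}). In section \ref{sec-spec} we identify the entropy with the leading eigenvalue and prove the results stated above.

\section{Arcs and their descendants}\label{sec-arcs}

This section contains the only use of high derivatives in our estimates. We show that the image of an almost straight curve splits into few almost straight curves, and then we fix the constants for the rest of the paper.

\subsection{Tame curves}

Let $r\geq2$. A non-constant $C^r$ map $\sigma:[0,1]\to M$ is {\it tame} if, in the supremum norm,
$$\|\sigma^{(j)}\|\leq\tfrac1{10}\|\sigma'\|\qquad(2\leq j\leq r).$$
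Any two values of $\sigma'$ then differ by at most $\|\sigma'\|/10$. So the speed is at least $\frac9{10}\|\sigma'\|$, and every chord is at least $\frac9{10}$ of the length it subtends. The curvature is at most $1/\ell(\sigma)$.

On a subinterval of length $a$, the maximal speed is at least $(1-\frac{1-a}{10})\|\sigma'\|\geq a\|\sigma'\|$. Hence the restriction of $\sigma$ to any subinterval is tame. Here and below, restrictions are affinely reparametrized by $[0,1]$.

The next lemma is a version of the reparametrization lemma of \cite{Bu}.

\begin{lemma}\label{lem-cut}
For each $r$ there is a constant $C_r$ with the following property. Let $G$ be a $C^r$ diffeomorphism of $M$, and let $A\geq2$ be an upper bound for $\|DG^{\pm1}\|$. There is $\delta>0$, depending only on $r$, $A$ and a bound for the $C^r$ norm of $G$, such that for every tame $\sigma$ with $\ell(\sigma)\leq\delta$, the interval $[0,1]$ can be cut into at most
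$$K=C_rA^{2/(r-1)}\log A$$
intervals, on each of which $G\circ\sigma$ is tame.
\end{lemma}

\begin{proof}
Put $l=\|\sigma'\|$ and $v=(G\circ\sigma)'$, so that $l/(2A)\leq|v|\leq Al$. Extend $G$ by composing it with the nearest point projection onto $M$. The chain rule gives $v^{(r-1)}=DG(\sigma)\sigma^{(r)}+O(l^2)$. Hence $\|v^{(r-1)}\|\leq Al$ if $\delta$ is small.

Cut $[0,1]$ into $\lceil(8A^2)^{1/(r-1)}\rceil$ equal intervals. Their length $b$ satisfies
$$b^{r-1}\|v^{(r-1)}\|\leq\tfrac14\min|v|.$$
On each of them, $v$ is therefore within $\frac14\min|v|$ of a Taylor polynomial $P$ of degree at most $r-2$. If $|P|$ is not constant, cut again wherever it equals an integer power of $2$. There are $O(r\log A)$ such points.

On each resulting interval, $|v|$ varies by a factor at most $4$. Let $w$ be the restriction of $v$ to such an interval. Then $\|w\|\leq4\min|w|$ and $\|w^{(r-1)}\|\leq\min|w|$. By interpolation, all the derivatives of $w$ of order at most $r-1$ are bounded by $C'\min|w|$, where $C'$ depends only on $r$. A last subdivision into $\lceil10C'\rceil$ equal parts makes $G\circ\sigma$ tame.
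\end{proof}

\subsection{Choice of the constants}\label{sec-const}

Fix $f$ with $h(f)>0$, and fix $0<s<h(f)/\Lambda(f)$. In particular $s<1$. Choose $\eps>0$, and then $r$, so that
$$s\Lambda(f)+\frac{30\eps}s<h(f),\qquad \frac2{r-1}\log\max\|Df^{\pm1}\|<\eps.$$
For a large integer $p$, set
$$F=f^p,\qquad \lambda=e^{h(F)},\qquad \kappa=e^{p\eps},\qquad E=2\max\|DF\|.$$
Let $\CU$ be a $C^r$-bounded neighborhood of $F$ in which $\|DG\|\leq E$ and $\|DG^{\pm1}\|\leq A:=2\max\|DF^{\pm1}\|$. Lemma \ref{lem-cut} provides constants $K$ and $\delta$ that are valid in all of $\CU$. We fix $p$ so large that
\begin{equation}\label{eq-const}
4K\leq\kappa,\qquad E^s\leq\lambda\kappa^{-30/s}.
\end{equation}
Note that $\lambda\geq\kappa^{30}$. We shall shrink $\CU$ finitely many times.

From now on, an {\it arc} is the oriented image of a tame curve of length at most $\delta$, and $\CA$ is the set of arcs. A subarc of an arc is an arc, and every $C^r$ curve can be cut into finitely many arcs.

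\subsection{Counting the descendants}

Let $G\in\CU$. For each arc $\gamma$ we choose, once and for all, a subdivision of $G\gamma$ into at most $K$ tame curves. We cut each of these, of length $l$ say, into $c=\lceil l/\delta\rceil$ arcs of equal length. These arcs are the {\it children} of $\gamma$, and $c$ is their {\it cutting number}. Three facts follow from the definition:
\begin{itemize}
\item[-] an arc has at most $D:=K+E$ children;
\item[-] the sum of $1/c$ over the children of an arc is at most $K$;
\item[-] a child with $c>1$ is longer than $\delta/2$.
\end{itemize}
The descendants of $\gamma$ in generation $n$ form a subdivision $\CT_n(\gamma)$ of $G^n\gamma$.

For a unit vector $v\in T_xM$, define the {\it tangential} and {\it normal multipliers}
$$t_n(x,v)=|DG^n(x)v|,\qquad N_n(x,v)=\frac{|\det DG^n(x)|}{t_n(x,v)}.$$
Both are at most $E^n$. Both are multiplicative cocycles over the map $\widehat G$ that $G$ induces on the unit tangent bundle. When $x$ lies on a given arc and $v$ is its tangent vector, we omit $v$.

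\begin{lemma}\label{lem-count}
Let $G\in\CU$, $\gamma\in\CA$ and $n\geq1$.
\begin{itemize}
\item[$a)$] We have $\displaystyle\#\CT_n(\gamma)\leq K^n+\frac2\delta\sum_{j=1}^nK^{n-j}\ell(G^j\gamma)$.
\item[$b)$] Let $X\geq1$. At most $\kappa^nX$ elements of $\CT_n(\gamma)$ contain a point $G^nx$ such that $t_j(x)\leq X$ for all $j\leq n$.
\item[$c)$] Let $S\subset M$ satisfy $\diam G^jS\leq\delta$ for $0\leq j\leq n$. At most $\kappa^n$ elements of $\CT_n(\gamma)$ meet $G^nS$.
\end{itemize}
\end{lemma}

\begin{proof}
For an element of $\CT_n(\gamma)$, let $\gamma=\gamma_0,\gamma_1,\dots,\gamma_n$ be its line of descent, with cutting numbers $c_1,\dots,c_n$. Let $j$ be the last index with $c_j>1$, and put $j=0$ if there is none.

If $j\geq1$, there are at most $2\ell(G^j\gamma)/\delta$ possibilities for $\gamma_j$. In each later generation there are at most $K$ choices. This proves $a)$.

The speed of a tame curve varies by a factor at most $10/9$. For an element as in $b)$, it follows that
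$$\ell(\gamma_i)\leq\frac{2}{c_i}\,t_1(G^{i-1}x)\,\ell(\gamma_{i-1}).$$
If $j\geq1$, we get $\delta/2<2^jX\delta/(c_1\cdots c_j)$. So in all cases $c_1\cdots c_n\leq2^{n+1}X$. The sum of $(c_1\cdots c_n)^{-1}$ over $\CT_n(\gamma)$ is at most $K^n$. Hence there are at most $2(2K)^nX\leq\kappa^nX$ such elements.

Finally, a set of diameter at most $\delta$ meets at most four of the children cut from one tame curve. This gives the bound $(4K)^n\leq\kappa^n$ in $c)$.
\end{proof}

\section{Contraction in the normal direction}\label{sec-normal}

For $\beta\in\CT_n(\gamma)$, let $N(\beta)$ be the maximum of $N_n$ on $G^{-n}\beta$. In this section we show that the weights $N(\beta)^s$ bring the growth of $\CT_n(\gamma)$ strictly below $\lambda^n$.

\subsection{Three types of orbit segments}

Put $\rho=\kappa^{4/s}$, and let $B(x,\cdot)$ denote closed Riemannian balls.

\begin{definition}
We say that $(x,v)$ starts a window of length $q$ for $G$
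\begin{itemize}
\item[-] of type I, if $N_q(x,v)<\rho^{-q}$;
\item[-] of type II, if $t_j(x,v)<\kappa^q$ for $0\leq j\leq q$;
\item[-] of type III, if $\diam G^{-j}B(G^qx,\rho^{-3q})<\delta$ for $0\leq j\leq q$.
\end{itemize}
\end{definition}

Type I is the behavior of an unstable curve near a saddle. Type II accounts for the folds, and type III for orbits that behave as if they were near a source. Each condition is open in $(G,x,v)$.

\begin{lemma}\label{lem-window}
If $q_0$ is large and $q_1\geq q_0$, the following holds after shrinking $\CU$. Fix a type and a length $q\in[q_0,q_1]$. There are numbers $Z$ and $W$, with $ZW\leq(\lambda\kappa^{-2})^q$, such that for all $G\in\CU$ and $\gamma\in\CA$:
\begin{itemize}
\item[-] every $x\in\gamma$ that starts such a window satisfies $N_q(x)^s\leq W$;
\item[-] at most $Z$ elements of $\CT_q(\gamma)$ contain the image $G^qx$ of such a point.
\end{itemize}
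\end{lemma}

\begin{proof}
For type I we take $W=\kappa^{-4q}$. By the definition of the entropy, for $q$ large, $M$ is covered by at most $(\lambda\kappa)^q$ sets $S$ with $\diam F^jS\leq\delta/2$ for $0\leq j\leq q$. If $q\leq q_1$ and $G$ is close to $F$, lemma \ref{lem-count} $c)$ applies to these sets. So we may take $Z=(\lambda\kappa^2)^q$.

For the other two types we take $W=E^{sq}\leq\lambda^q\kappa^{-30q/s}$. For type II, lemma \ref{lem-count} $b)$ gives $Z=\kappa^{2q}$.

For type III, choose a maximal $\rho^{-3q}$-separated subset among the points $G^qx$ concerned. It has $O(\rho^{6q})$ elements. The balls of radius $\rho^{-3q}$ around them cover all these points, and lemma \ref{lem-count} $c)$ applies to their preimages under $G^q$. For $q$ large we may take $Z=\kappa^{2q}\rho^{6q}=\kappa^{(2+24/s)q}$.

As $s<1$, the product $ZW$ satisfies the required bound in the three cases.
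\end{proof}

\begin{lemma}\label{lem-most}
Given $q_0$ and $\eta>0$, there exist $q_1$, $n_0$ and a neighborhood of $F$ with the following property. For $G$ in this neighborhood, in every orbit segment of $\widehat G$ of length $n\geq n_0$, all but at most $\eta n$ points start a window of length in $[q_0,q_1]$.
\end{lemma}

\begin{proof}
{\bf Step 1 -} Let $G=F$, and let $\nu$ be an ergodic $\widehat F$-invariant probability. We claim that $\nu$-almost every point starts windows of all large lengths.

Put $a=\int\log t_1\,d\nu$ and $b=\int\log N_1\,d\nu$. If $b<-\log\rho$, Birkhoff's theorem gives windows of type I. If $a\leq0$, it gives windows of type II.

In the remaining case $\min(a,b)\geq-\log\rho$. Now $a$ and $b$ are the two Lyapunov exponents of the projection $\mu$ of $\nu$ to $M$. So there is an integer $u$ with $\int\log^+\|DF^{-u}\|\,d\mu<2u\log\rho$. For small $\xi>0$, the same inequality holds for the function
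$$\psi(y)=\max_{B(y,\xi)}\log^+\|DF^{-u}\|.$$
For almost every $x$ and all large $q$, we then have $\sum_{i=0}^q\psi(F^ix)<2uq\log\rho$. Some residue class of $i$ modulo $u$ contributes less than $2q\log\rho$ to this sum.

Pull back $B(F^qx,\rho^{-3q})$ to the last time in this class, and continue by blocks of $u$ iterates. As long as the radius is less than $\xi$, the block that starts from $F^ix$ multiplies it by at most $e^{\psi(F^ix)}$. By induction, the radius is $O(\rho^{-q})$ at all times from $q$ down to $0$. For $q$ large we obtain a window of type III.

\medskip
{\bf Step 2 -} Let $Y_{q_1}$ be the set of points that start no window for $F$ of length in $[q_0,q_1]$. These sets are compact and decrease with $q_1$.

Suppose that the lemma fails. For each $q_1$ there are then maps $G_i\to F$ and orbit segments of $\widehat G_i$, with lengths tending to infinity, that violate the conclusion. A limit of their empirical measures is $\widehat F$-invariant. It gives mass at least $\eta$ to $Y_{q_1}$, because windows are defined by conditions open in $(G,x,v)$. A further limit, as $q_1\to\infty$, is an invariant probability that gives mass at least $\eta$ to $\bigcap Y_{q_1}$. By the ergodic decomposition, this contradicts step 1.
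\end{proof}

\subsection{The weighted count}

\begin{proposition}\label{prop-normal}
If $\CU$ is small enough, there is $n_1$ such that
$$\sum_{\beta\in\CT_n(\gamma)}N(\beta)^s\leq(\lambda/\kappa)^n$$
for all $n\geq n_1$, $G\in\CU$ and $\gamma\in\CA$.
\end{proposition}

\begin{proof}
Take $q_0$ large and $\eta$ small, in terms of $\kappa$, $D$ and $E$. Let $q_1$ be given by lemma \ref{lem-most}, and shrink $\CU$ so that both previous lemmas apply.

For each $\beta\in\CT_n(\gamma)$, choose a point $x_\beta\in G^{-n}\beta$ at which $N(\beta)$ is attained. We cut its orbit segment of length $n$ into blocks, starting from time $0$. Suppose that a block is to begin at time $i$. If $i\leq n-q_1$ and a window of length in $[q_0,q_1]$ starts at that time, we take one such window as the block. Otherwise the block is a single step. There are at most $\eta n+q_1$ single steps.

The {\it pattern} of $\beta$ is the list of the initial times of its blocks, each labelled I, II, III or ``single''. This list has at most $(\eta+1/q_0)n+q_1$ entries. By the choice of $q_0$ and $\eta$, there are at most $\kappa^{n/3}$ patterns when $n$ is large.

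Fix a pattern. Given the ancestor of $\beta$ at the beginning of a window, lemma \ref{lem-window} leaves at most $Z$ possibilities for its ancestor at the end, and the window contributes a factor at most $W$ to $N(\beta)^s$. For a single step, the corresponding bounds are $D$ and $E^s$. Since $\lambda\kappa^{-2}\geq1$, the sum of $N(\beta)^s$ over the arcs with this pattern is at most
$$(\lambda\kappa^{-2})^n(DE^s)^{\eta n+q_1}\leq(\lambda\kappa^{-2})^n\kappa^{n/3}$$
for $n$ large. It remains to sum over the patterns.
\end{proof}

\section{H\"older functions of arcs}\label{sec-space}

We now introduce a Banach space on which every map of $\CU$ acts, and we turn proposition \ref{prop-normal} into an inequality for this action.

\subsection{The space and the operator}

A {\it matching} of two curves is an orientation preserving homeomorphism between them. Its {\it size} is the largest distance between two matched points. Let $\dist(\gamma,\gamma')$ be the infimum of the sizes of all matchings. Tame parametrizations of arcs are uniformly Lipschitz, so $(\CA,\dist)$ is totally bounded.

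A function $\Phi:\CA\to\mathbb C$ is {\it additive} if $\Phi(\gamma)=\Phi(\gamma_1)+\Phi(\gamma_2)$ whenever $\gamma$ is cut into $\gamma_1$ and $\gamma_2$. It then extends additively to all $C^r$ curves. Put
$$|\Phi|=\sup_{\gamma\in\CA}|\Phi(\gamma)|,\qquad
[\Phi]=\sup_{\gamma\neq\gamma'\in\CA}\frac{|\Phi(\gamma)-\Phi(\gamma')|}{\dist(\gamma,\gamma')^s},\qquad
\|\Phi\|=|\Phi|+[\Phi].$$
Let $\CB$ be the Banach space of additive functions with $\|\Phi\|<\infty$. By the Arzel\`a--Ascoli theorem, its unit ball is compact for the weak norm $|\cdot|$.

Comparing an arc with one of its halves bounds the value of $\Phi$ on the other half. This gives
\begin{equation}\label{eq-short}
|\Phi(\gamma)|\leq2[\Phi]\,\ell(\gamma)^s.
\end{equation}

The length belongs to $\CB$. Indeed, parametrize two arcs $\gamma$, $\gamma'$ according to a matching of size $d$. Let $\tau$ be the unit tangent of $\gamma$, whose total variation is at most $1$. Then $\ell(\gamma)-\ell(\gamma')\leq\int\langle\tau,d(\gamma-\gamma')\rangle$, and an integration by parts bounds this by $3d$. Hence
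\begin{equation}\label{eq-length}
|\ell(\gamma)-\ell(\gamma')|\leq3\dist(\gamma,\gamma').
\end{equation}

For $G\in\CU$ we define $\CL_G\Phi(\gamma)=\Phi(G\gamma)$. Clearly
\begin{equation}\label{eq-weak}
|\CL_G^n\Phi(\gamma)|\leq|\Phi|\,\#\CT_n(\gamma)\leq D^n|\Phi|.
\end{equation}

Suppose that two matched curves are cut into $a$ and $b$ arcs respectively. Transporting the cuts by the matching, we obtain at most $a+b$ pairs of matched arcs. We call this the {\it common refinement}. It shows that $\CL_G$ is bounded on $\CB$, uniformly for $G\in\CU$. Applied to the matching $Gx\mapsto G'x$, it also gives
\begin{equation}\label{eq-pert}
|(\CL_G-\CL_{G'})\Phi|\leq2D\,[\Phi]\,d(G,G')^s\qquad(G,G'\in\CU).
\end{equation}

\subsection{Matching the images of two arcs}

Under iteration, two nearby arcs slide along each other. The next lemma says that this sliding is felt only at the ends.

\begin{lemma}\label{lem-slide}
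Given $n$ and $l_0>0$, there is $d_0>0$ with the following property. Let $G\in\CU$, and let $\gamma$, $\gamma'$ be arcs with $\ell(\gamma)\geq l_0$ and $\dist(\gamma,\gamma')<d\leq d_0$. At each end, one can remove from one of the curves $G^n\gamma$, $G^n\gamma'$ a (possibly empty) arc of length at most $5E^nd$, so that the remaining curves have a matching $G^nx\leftrightarrow G^nx'$ with
$$|G^nx-G^nx'|\leq2N_n(x)\,d\leq4N_n(x')\,d.$$
\end{lemma}

\begin{proof}
In this proof the implied constants depend on $n$, $l_0$ and $\CU$. Fix a matching of $\gamma'$ with $\gamma$ of size less than $d$, and denote by $x^*\in\gamma$ the partner of $x'\in\gamma'$.

By (\ref{eq-length}), we may assume that $\ell(\gamma')\geq l_0/2$. So both arcs, and their images under $G^n$, have bounded curvature. Comparing matched chords of length about $\sqrt d$, we see that the unit tangents at $x^*$ and $x'$ differ by $O(\sqrt d)$. The same is true at their images.

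Prolong $\gamma$ a little at both ends, keeping its curvature bounded. For $x'\in\gamma'$, there is a unique point $x$ near $x^*$ on the prolonged arc such that $G^nx'-G^nx$ is orthogonal to $G^n\gamma$ at $G^nx$. It satisfies $|x-x^*|=O(d)$. The two image curves are close and almost parallel. By the implicit function theorem, $G^nx'\mapsto G^nx$ is therefore an increasing $C^1$ map, with derivative close to $1$ in arclength.

Corresponding endpoints of $G^n\gamma$ and $G^n\gamma'$ are within $2E^nd$ of each other. So this map becomes a matching once a piece of length at most $5E^nd$ is removed at each end. These pieces are arcs when $d_0$ is small, because the two curves have parametrizations with bounded $C^r$ norm and speed bounded from below.

Let $w$ be the orthogonal projection of $x'-x$ on $T_xM$. Then
$$G^nx'-G^nx=DG^n(x)w+O(d^2).$$
The vector $x^*-x$ is tangent to $\gamma$ up to $O(d^2)$, and $|x'-x^*|<d$. So the component of $w$ normal to $\gamma$ has length at most $d+O(d^2)$. Modulo tangent directions, $DG^n(x)$ multiplies this component by $N_n(x)$. As $G^nx'-G^nx$ is orthogonal to $G^n\gamma$, its length is at most $N_n(x)d+O(d^2)$.

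The functions $N_n$, for $G\in\CU$, are equicontinuous and bounded away from zero on the unit tangent bundle. Both inequalities follow for $d_0$ small.
\end{proof}

\subsection{The Lasota--Yorke inequality}

Set $\theta=\lambda\kappa^{-1/2}$, so that $K<\theta<\lambda$.

\begin{proposition}\label{prop-LY}
There are $n$ and $C$ such that, for all $G\in\CU$ and $\Phi\in\CB$,
$$[\CL_G^n\Phi]\leq\theta^n[\Phi]+C|\Phi|.$$
\end{proposition}

\begin{proof}
Fix $n\geq n_1$ with $26\leq\kappa^{n/2}$. Put $l_0=\delta E^{-n}/2$, and let $d_0\leq l_0/3$ be given by lemma \ref{lem-slide}. For two arcs $\gamma,\gamma'$ and any $d>\dist(\gamma,\gamma')$, we estimate
$$\Delta=|\Phi(G^n\gamma)-\Phi(G^n\gamma')|.$$

If $d>d_0$, then $\Delta\leq2D^nd_0^{-s}|\Phi|\,d^s$ by (\ref{eq-weak}).

Suppose next that $d\leq d_0$ and $\ell(\gamma)<l_0$. By (\ref{eq-length}), both arcs have length at most $\delta E^{-n}$. All cutting numbers up to generation $n$ are then equal to $1$, so each arc has at most $K^n$ descendants in that generation. We push forward by $G^n$ a matching of size less than $d$, and take the common refinement. By (\ref{eq-const}),
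$$\Delta\leq2K^n[\Phi](2E^nd)^s\leq4(\lambda/\kappa)^n[\Phi]\,d^s.$$

Suppose finally that $d\leq d_0$ and $\ell(\gamma)\geq l_0$, and apply lemma \ref{lem-slide}. By (\ref{eq-short}) and (\ref{eq-const}), the two removed arcs contribute at most $20(\lambda/\kappa)^n[\Phi]\,d^s$ to $\Delta$.

On the matched parts, take the common refinement of $\CT_n(\gamma)$ and $\CT_n(\gamma')$. Charge the first pair to the element of $\CT_n(\gamma)$ that contains its arc in $G^n\gamma$. Every other pair begins at the initial point of an element of $\CT_n(\gamma)$ or of $\CT_n(\gamma')$, and we charge it to such an element. No element is charged twice. A pair charged to $\beta\in\CT_n(\gamma)$ is at distance at most $2N(\beta)d$, and a pair charged to $\beta'\in\CT_n(\gamma')$ is at distance at most $4N(\beta')d$. By proposition \ref{prop-normal}, the pairs contribute at most $6(\lambda/\kappa)^n[\Phi]\,d^s$.

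Since $26(\lambda/\kappa)^n\leq\theta^n$, the result follows when $d$ decreases to $\dist(\gamma,\gamma')$.
\end{proof}

By iteration we obtain, uniformly in $G\in\CU$ and $j\geq0$,
\begin{equation}\label{eq-LY}
\|\CL_G^j\Phi\|\leq C\theta^j\|\Phi\|+C\sum_{i=0}^j\theta^{j-i}|\CL_G^i\Phi|.
\end{equation}

\section{Spectrum and entropy}\label{sec-spec}

In this section we show that the leading eigenvalue of $\CL_G$ is $\lambda_G:=e^{h(G)}$, and we follow it as $G$ varies. We use the following known results.

\begin{itemize}
\item[-] (Yomdin \cite{Y1}, Newhouse \cite{N1}.) For $G\in\Diff^\infty(M)$, the entropy $h(G)$ is the supremum of $\limsup_n\frac1n\log\ell(G^n\gamma)$ over all $C^\infty$ curves $\gamma$.

\item[-] (Katok \cite{Ka}, Newhouse \cite{N2}.) The entropy is continuous on $\Diff^\infty(M)$. So, on shrinking $\CU$, we may assume that $\lambda_G$ is as close to $\lambda$ as we wish. In particular we assume $\lambda_G>(\lambda+\theta)/2$. The set $\CU$ remains a $C^{r'}$-neighborhood for some finite $r'$.

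\item[-] (Hennion \cite{He}; Keller and Liverani \cite[Theorem 1 and Corollary 1]{KL}.) Let $(\CB,\|\cdot\|)$ be a Banach space whose unit ball is compact for a weaker norm $|\cdot|$. Consider operators $L$ that satisfy, with common constants $C$ and $\theta<R$,
$$|L^j\Phi|\leq CR^j|\Phi|,\qquad \|L^j\Phi\|\leq C\theta^j\|\Phi\|+CR^j|\Phi|.$$
The spectrum of each of them in $\{|z|>\theta\}$ consists of isolated eigenvalues of finite multiplicity. Fix one operator $L_0$, and a small circle around one such eigenvalue. Let $\Pi_L$ be the spectral projection of $L$ associated with this circle. If $\sup_{\|\Phi\|\leq1}|(L-L_0)\Phi|$ is small enough, then the resolvent of $L$ is uniformly bounded on the circle, $\Pi_L$ has the same rank as $\Pi_{L_0}$, and the two norms are uniformly equivalent on the range of $\Pi_L$. As this supremum tends to zero, so does $\sup_{\|\Phi\|\leq1}|(\Pi_L-\Pi_{L_0})\Phi|$.
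\end{itemize}
By (\ref{eq-weak}), (\ref{eq-pert}) and (\ref{eq-LY}), the last result applies to the operators $\CL_G$.

\subsection{The leading eigenvalue}

We first observe that a non-zero $\Phi\in\CB$ cannot vanish on all the $C^\infty$ arcs. Indeed, if $\Phi(\gamma)\neq0$, then $\Phi$ is non-zero on one of the two halves of a tame parametrization of $\gamma$. This half satisfies the inequalities that define an arc strictly. So its $C^\infty$ approximations are arcs, and the claim follows from the continuity of $\Phi$.

\begin{proposition}\label{prop-eigen}
For $G\in\CU$, the number $\lambda_G$ is the spectral radius of $\CL_G$, and it is an eigenvalue.
\end{proposition}

\begin{proof}
We have $\ell\in\CB$ and $\CL_G^j\ell(\gamma)=\ell(G^j\gamma)$. So the spectral radius is at least $\lambda_G>\theta$, and it is the modulus of an eigenvalue $z$. Let $\Phi$ be an eigenvector, and let $\gamma$ be a $C^\infty$ arc with $\Phi(\gamma)\neq0$. By (\ref{eq-weak}),
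$$|z|^j|\Phi(\gamma)|\leq|\Phi|\,\#\CT_j(\gamma).$$
By lemma \ref{lem-count} $a)$, the right hand side grows at rate at most $\max(K,\lambda_G)=\lambda_G$. Thus $|z|=\lambda_G$.

Suppose that $\lambda_G$ is not in the spectrum, so that the resolvent is holomorphic in a disc around it. Choose a $C^\infty$ arc $\gamma$ for which $z_0=\limsup\ell(G^j\gamma)^{1/j}$ lies in this disc. For $|z|>\lambda_G$ we have
\begin{equation}\label{eq-series}
\big((z-\CL_G)^{-1}\ell\big)(\gamma)=\sum_{j\geq0}z^{-j-1}\ell(G^j\gamma).
\end{equation}
The series has non-negative coefficients, so by Pringsheim's theorem it is singular at $z_0$. But the left hand side continues it across $z_0$, which is a contradiction.
\end{proof}

Near $f$ we have $h(g^p)=p\,h(g)$ and $d(g^p,g'^p)\leq C\,d(g,g')$. It is therefore enough to prove the inequalities of Theorems A and B for maps close to $F$.

\subsection{Proof of Theorem A}

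Let $m$ be the algebraic multiplicity of the eigenvalue $\lambda$ of $\CL_F$, and fix a small circle around $\lambda$. For $G$ close to $F$, the operator $\CL_G$ has $m$ eigenvalues $z_1,\dots,z_m$ inside the circle, counted with multiplicity, and $\lambda_G$ is one of them.

The function $(z-z_1)\cdots(z-z_m)(z-\CL_G)^{-1}$ is holomorphic inside the circle and uniformly bounded on it. Since $|z_i|\leq\lambda_G$, the maximum principle gives
\begin{equation}\label{eq-resolvent}
\|(z-\CL_G)^{-1}\|\leq C(z-\lambda_G)^{-m}
\end{equation}
for every real $z>\lambda_G$ inside the circle.

Now let $G$ and $G'$ be close to $F$, with $z:=\lambda_{G'}>\lambda_G$. Choose $\Phi$ with $\CL_{G'}\Phi=z\Phi$ and $|\Phi|=1$. Proposition \ref{prop-LY} gives $(z^n-\theta^n)[\Phi]\leq C$, so $[\Phi]$ is uniformly bounded. Put
$$\Psi=(z-\CL_G)\Phi=(\CL_{G'}-\CL_G)\Phi.$$
By (\ref{eq-pert}), $|\Psi|\leq C\,d(G,G')^s$.

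As $z$ exceeds the spectral radius of $\CL_G$, we have $\Phi=\sum_jz^{-j-1}\CL_G^j\Psi$. We use in turn (\ref{eq-weak}), lemma \ref{lem-count} $a)$, and (\ref{eq-series}) together with (\ref{eq-resolvent}). For every arc $\gamma$, this gives
\begin{align*}
|\Phi(\gamma)|&\leq|\Psi|\sum_{j\geq0}z^{-j-1}\#\CT_j(\gamma)\\
&\leq C|\Psi|\Big(1+\sum_{j\geq0}z^{-j-1}\ell(G^j\gamma)\Big)\leq C|\Psi|\,(z-\lambda_G)^{-m}.
\end{align*}
The supremum of the left hand side is $1$. Hence $\lambda_{G'}-\lambda_G\leq C\,d(G,G')^{s/m}$, which proves Theorem A with $\alpha=s/m$. \qed

\subsection{Proof of Theorem B}

Given $\alpha<h(f)/\Lambda(f)$, we choose $s>\alpha$ in section \ref{sec-const}. The first step is a reduction to finite dimension that loses almost nothing in the exponent.

Fix $G_0\in\CU$ and a small circle around $\lambda_0=\lambda_{G_0}$. For $G$ close to $G_0$, let $V_G$ be the range of the corresponding spectral projection of $\CL_G$. We write $\Pi$ for the projection of $\CL_{G_0}$, $V$ for its range, and $T$ for the restriction of $\CL_{G_0}$ to $V$.

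\begin{lemma}\label{lem-matrix}
For $G$ close to $G_0$, the restriction of $\CL_G$ to $V_G$ is conjugate to an endomorphism $T_G$ of $V$ with $\|T_G-T\|\leq C\,d(G,G_0)^\alpha$.
\end{lemma}

\begin{proof}
The spectrum of $\CL_{G_0}$ on the circle $|z|=\lambda_0$ consists of finitely many isolated eigenvalues of finite multiplicity. So there is an integer $a$ such that, for $j\geq1$,
\begin{equation}\label{eq-poly}
\|\CL_{G_0}^j\|\leq Cj^a\lambda_0^j,\qquad \|T^{-j}\|\leq Cj^a\lambda_0^{-j}.
\end{equation}
Apply the first bound to $\ell$. With lemma \ref{lem-count} $a)$ and (\ref{eq-weak}), it yields the weak estimate $|\CL_{G_0}^j\Psi|\leq Cj^a\lambda_0^j|\Psi|$ for all $\Psi\in\CB$. Since $\Pi=T^{-j}\Pi\CL_{G_0}^j$, inequality (\ref{eq-LY}) gives
$$\|\Pi\Psi\|\leq Cj^{2a}\big((\theta/\lambda_0)^j\|\Psi\|+|\Psi|\big).$$
Let $d=d(G,G_0)$, and take $\Psi=(\CL_G-\CL_{G_0})\Phi$ with $\|\Phi\|\leq1$. Then $\|\Psi\|\leq C$ and $|\Psi|\leq Cd^s$. Choosing for $j$ a large multiple of $|\log d|$, we get
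$$\|\Pi(\CL_G-\CL_{G_0})\|\leq Cd^s|\log d|^{2a}\leq Cd^\alpha.$$

By the theorem of Keller and Liverani, $\dim V_G=\dim V$. Also, for $G$ close to $G_0$, every $\Phi\in V_G$ satisfies $\|\Phi\|\leq C|\Phi|$ and $|\Pi\Phi-\Phi|\leq|\Phi|/2$. So $\Pi$ restricts to an isomorphism $P:V_G\to V$, with uniformly bounded inverse. The operator $T_G=P\CL_GP^{-1}$ satisfies $T_G-T=\Pi(\CL_G-\CL_{G_0})P^{-1}$, and the lemma follows.
\end{proof}

We now take $G_0=F$ and $m=\dim V$. The existence of the integer $k$ follows from (\ref{eq-poly}) applied to $\ell$, since every curve is a finite union of arcs.

\medskip\noindent
{\bf - The lower bound.} The eigenvalues of $T_G$ have modulus at most $\lambda_G$, and $\operatorname{tr}T=m\lambda$. Therefore
$$m\lambda_G\geq|\operatorname{tr}T_G|\geq m\lambda-C\,d(G,F)^\alpha.$$

\medskip\noindent
{\bf - The upper bound.} Let $k$ be any integer as in the statement. We claim that $(T-\lambda)^k=0$. Otherwise there is $\Phi\in V$ with $(T-\lambda)^k\Phi\neq0$ and $(T-\lambda)^{k+1}\Phi=0$. Take a $C^\infty$ arc $\gamma$ on which $(T-\lambda)^k\Phi$ does not vanish. Then $|\CL_F^j\Phi(\gamma)|$ is comparable to $j^k\lambda^j$. By (\ref{eq-weak}) and lemma \ref{lem-count} $a)$, however, it is $O(j^{k-1}\lambda^j)$. This proves the claim.

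It follows that $\|(z-T)^{-1}\|\leq C|z-\lambda|^{-k}$ near $\lambda$. As $\lambda_G$ is an eigenvalue of $T_G$, we conclude that
$$|\lambda_G-\lambda|^k\leq C\|T_G-T\|\leq C\,d(G,F)^\alpha.$$

\medskip\noindent
{\bf - The open and dense set.} The set $\{h>\alpha\Lambda\}$ is open, because $h$ is continuous and $\Lambda$ is upper semi-continuous. So it is enough to work near each of its points $f$.

Let $m(G)$ be the algebraic multiplicity of $\lambda_G$. For $G$ close to any $G_0\in\CU$, we have $m(G)\leq\dim V_G=m(G_0)$. Thus $g\mapsto m(g^p)$ is upper semi-continuous, with positive integer values. It is therefore locally constant on an open and dense subset of a neighborhood of $f$.

Let $g_0$ belong to this subset, let $g$ be close to $g_0$, and put $G_0=g_0^p$, $G=g^p$. All the eigenvalues of $T_G$ are then equal to $\lambda_G$. Taking traces in lemma \ref{lem-matrix}, we get $|\lambda_G-\lambda_{G_0}|\leq C\,d(G,G_0)^\alpha$. This completes the proof of Theorem B. \qed

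\subsection{Proof of Corollary C}

We realize the H\'enon maps near a given parameter $(a_0,b_0)$ as a smooth family on the sphere, with the same entropy. Choose $R$ so large that, for all nearby parameters, the bounded orbits lie in $(-R,R)^2$ and
$$x^2-a-|b|(R+1)\geq|x|+1\qquad\text{for }|x|\geq R.$$
Choose a smooth function $P$ that equals $x^2$ on $[-R,R]$, is at least $x^2$ on $[-R-1,R+1]$, and is constant for $|x|\geq R+1$. Choose an increasing diffeomorphism $Q:\R\to(-R-1,R+1)$ that is the identity on $[-R,R]$, with $|b|Q'(x)<1/2$ for $x\geq R+1$. The map
$$H_{a,b}(x,y)=(P(x)-a-by,\;Q(x))$$
is an embedding of the plane, and it agrees with the H\'enon map on $[-R,R]^2$. It sends a long rectangle $[-R',R']\times[-R-1,R+1]$ into its interior. Rounding the corners, we obtain a disc $\Omega$ with the same property.

If an orbit in $\Omega$ reaches the region $|x|\geq R$, it stays in the region $x\geq R+1$ from the next iterate on. There $H_{a,b}^2$ is a contraction. So the non-wandering points in $\Omega$ are one sink and points on bounded orbits of the H\'enon map.

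As in the construction of Smale's horseshoe, extend $H_{a_0,b_0}|_\Omega$ to a diffeomorphism of the sphere under which the complement of $\Omega$ is repelled from a single source. Composing with diffeomorphisms close to the identity and supported near $\Omega$, we obtain such extensions for all nearby parameters, depending smoothly on $(a,b)$. Their entropy is $h(a,b)$, and Theorem A applies. \qed

\end{document}
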